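\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{teos}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{exe}[teo]{Example}
\newtheorem{oss}[teo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\de}{\partial}
\newcommand{\debar}{\overline{\partial}}
\newcommand{\Kur}{\operatorname{Kur}}
\newcommand{\KS}{\operatorname{KS}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Jet}{\operatorname{Jet}}
\newcommand{\Ex}{\operatorname{Ex}}

\begin{document}

\title[Algebraicity of Kuranishi spaces]{Algebraicity of Kuranishi
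spaces of K\"ahler manifolds of Kodaira codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kuranishi space of a compact K\"ahler manifold of
dimension $n$ and Kodaira dimension at least $n-1$ is algebraic and,
up to a smooth factor, defined over $\Q$. This answers a question of
Vakil for these manifolds. No minimality or polarization is assumed.
\end{abstract}

\maketitle

{\bf Keywords.} Kuranishi Space, Elliptic Fibrations, Algebraic
Approximation, Differential Graded Lie Algebras.

\section{Introduction}

The small deformations of a compact complex manifold $X$ are
parametrized by its Kuranishi space $\Kur(X)$, a germ of a possibly
non-reduced complex space. It is cut out in $H^1(X,\Theta_X)$ by
convergent power series, which record the obstructions to deforming
$X$. It is natural to ask which germs arise in this way.

R.~Vakil \cite{Vakil} proved that, up to smooth factors, every
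singularity of finite type over $\Z$ occurs, already for surfaces
with very ample canonical bundle. In the introduction of that paper
he asks about the converse. Can the Kuranishi space of a compact
complex manifold, and in particular of a projective one, fail to be
of finite type over $\Z$? For instance, can it have the singularity
type of
\begin{equation}\label{eq pi}
xy(y-x)(y-\pi x)=0\,?
\end{equation}
Part of the problem is to decide whether $\Kur(X)$ is algebraic at
all. Isolated singularities are algebraic by a theorem of M.~Artin
\cite{Artin}, but H.~Whitney \cite{Whitney} showed that non-isolated
ones need not be.

The classical positive answers come from the Hilbert scheme. If an
ample line bundle on $X$ extends to all its deformations, as happens
when $H^2(X,\shO_X)=0$ or when $K_X$ is ample, then an open subset of
a Hilbert scheme is smooth over $\Kur(X)$. This argument breaks down
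as soon as $X$ has non-algebraic deformations. In order of decreasing
Kodaira dimension, these first appear for $\kappa(X)=\dim X-1$, where
the Iitaka fibration is elliptic and can be twisted by translations.

The deformations of such fibrations were studied by K.~Kodaira
\cite{Kodaira} for surfaces and by B.~Claudon, A.~H\"oring and
H.-Y.~Lin \cite{CHL} in higher dimension. Lin \cite{Lin} then proved
that every compact K\"ahler manifold $X$ of algebraic dimension
$\dim X-1$ has arbitrarily small projective deformations. These
results show that the projective fibres are dense in the Kuranishi
family, but they do not describe the equations of its base.

Our main result is the following (Corollary~\ref{cor main}).

\begin{teos}
Let $X$ be a compact K\"ahler manifold of dimension $n$. Assume that
$\kappa(X)\geq n-1$ or, more generally, that every sufficiently small
deformation of $X$ has algebraic dimension at least $n-1$. Then
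$\Kur(X)$ is isomorphic to a germ of a scheme of finite type over
$\C$. Moreover, there are a scheme $T$ of finite type over $\Q$, a
point $w\in T(\C)$ and an integer $m$ such that
$$
\Kur(X)\times(\C^m,0)\cong (T_\C^{an},w).
$$
\end{teos}

Together with Vakil's theorem, this determines the singularity types
of Kuranishi spaces in Kodaira codimension at most one: they are
exactly those of finite type over $\Q$. In particular, (\ref{eq pi})
does not occur. We do not settle Vakil's question for arbitrary
projective manifolds.

The proof has two parts. We first show that, in algebraic dimension
$n-1$, the projective approximations can be chosen without changing
the quasi-isomorphism type of the Kodaira--Spencer algebra, and hence
without changing the obstructions (Theorem~\ref{teo twist}). Twisting
by translations goes back to Kodaira, and the idea of keeping an
algebraic part of $X$ fixed, by means of Hodge theory, is due to Lin.
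Our twists depend on real parameters and have compact support, which
allows us to compare the two algebras directly.

We then show that approximations of this kind force algebraicity
(Theorem~\ref{teo criterion}). We attach to an analytic germ an
obstruction to being defined over $\Q$, and we annihilate it by using
the Galois conjugates of the projective fibres. Placing an analytic
germ in an algebraic family is the method of T.~Mostowski
\cite{Mostowski}, and the use of derivations to lower a field of
definition is familiar from the work of A.~Buium \cite{Buium}.

\section{Notation}

We denote by $\KS_X=A^{0,*}_X(\Theta_X)$ the Kodaira--Spencer
differential graded Lie algebra (DGLA) of a compact connected complex
manifold $X$, and by $R(X)$ the completed local ring of $\Kur(X)$.
For $\sigma\in\Aut(\C)$ and $A=\C[[h]]/I$, we put
$A^\sigma=\C[[h]]/\sigma(I)$, where $\sigma$ acts on coefficients.

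Let $\{X_s\}_{s\in S}$ be a small representative of the Kuranishi
family of $X=X_0$. We use the following facts.

\begin{itemize}
\item[(K1)] The family is versal at every $s\in S$ \cite{Bingener}.
Thus $\widehat\shO_{S,s}$ is a power series ring over $R(X_s)$.
\item[(K2)] If a sequence of complex structures converges smoothly to
that of $X_s$, then its terms are eventually isomorphic to fibres
$X_{s_i}$ with $s_i\to s$ (\cite{Kuranishi} and (K1)).
\item[(K3)] The ring $R(X)$ depends only on the quasi-isomorphism
type of $\KS_X$ (see \cite{Manetti}). If $X$ is projective, then
$R(X^\sigma)\cong R(X)^\sigma$, by GAGA.
\end{itemize}

A variety is a reduced and irreducible compact complex space $W$, and
$a(W)$ is its algebraic dimension. Products, subvarieties and images
of Moishezon varieties are Moishezon, and a K\"ahler Moishezon
manifold is projective. We also need the following.

\begin{itemize}
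\item[(M1)] If $W\to W'$ is surjective, then
$a(W)\leq a(W')+\dim W-\dim W'$ \cite[Theorem~3.8]{Ueno}.
\item[(M2)] If $a(W)=\dim W-1$, the general fibre of the algebraic
reduction of $W$ has genus one \cite[Theorem~12.4]{Ueno}.
\item[(M3)] Let $W$ be in Fujiki's class $\mathcal C$, and let
$W\to\Delta$ be a surjection onto a Moishezon variety of dimension
$\dim W-1$. If a proper subvariety of $W$ dominates $\Delta$, then $W$
is Moishezon \cite{Campana}.
\end{itemize}

\section{The twisted complex structure}\label{sec twist}

An \emph{elliptic open set} of $X$ is an open subset $U$ with a proper
holomorphic map $f:U\to B^\circ$ onto a connected normal space, having
the following local form. Each point of $B^\circ$ has a neighbourhood
$N$ such that $f^{-1}(N)\to N$ is the quotient of a smooth family of
curves of genus one over a ball by a finite group. This group acts
freely on the total space, and it acts on the central fibre $E'$ by
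translations.

The real torus $H_1(E',\R)/H_1(E',\Z)$ acts on the smooth family by
translations along the fibres. Each of its elements acts
holomorphically, because the periods are holomorphic on the ball. The
finite group acts trivially on $H_1(E',\Z)$, so the torus action
descends to $f^{-1}(N)$. There it is locally free, and its orbits are
the reduced fibres. The Lie algebras of these tori form a real local
system $\V$ of rank two on $B^\circ$, with stalks
$H_1(f^{-1}(b),\R)$. We regard sections of $\V$ as vector fields.

A tensor is \emph{invariant} if its Lie derivatives along the local
sections of $\V$ vanish. Averaging over the tori defines a projector
$\av$ from tensors on $U$ onto invariant tensors. It commutes with
$\de$ and $\debar$, and it is linear over invariant functions. An
invariant form is \emph{basic} if its contractions with the sections
of $\V$ vanish. By the local description, the basic forms give a fine
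resolution of the constant sheaf on $B^\circ$.

Let $\alpha$ be a closed basic $1$-form with values in $\V$, whose
support lies over a compact set $K\subset B^\circ$. Locally on
$B^\circ$ we have $\alpha=d\psi$, where $\psi$ is an invariant function
with values in $\V$. Translation by $\psi$ is a diffeomorphism
$e^\psi$ that preserves the fibres and commutes with the torus. Two
choices of $\psi$ differ by a constant. Hence, for a tensor $t$ on $X$
that is invariant near $f^{-1}(K)$, the formulas
$$
t^\alpha=(e^\psi)^*t\ \text{ near } f^{-1}(K),\qquad
t^\alpha=t\ \text{ outside } f^{-1}(K)
$$
define a tensor on $X$. For a $2$-form $\eta$, we get
\begin{equation}\label{eq twisted form}
\eta^\alpha(v,v')=\eta\bigl(v+\alpha(v),\,v'+\alpha(v')\bigr).
\end{equation}

Applying this to the complex structure $J$ of $X$, we obtain an
integrable complex structure $J^\alpha$. We call
$X^\alpha=(X,J^\alpha)$ the \emph{twist} of $X$ by $\alpha$. The maps
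$e^\psi$ are local isomorphisms from $X^\alpha$ to $X$, so $U$ is also
an elliptic open set of $X^\alpha$. If $\alpha$ tends to $0$ in a
finite-dimensional space of forms, then $J^\alpha$ converges smoothly
to $J$.

\begin{exe}
Let $Y$ be a projective manifold of general type with $b_1(Y)>0$, let
$E$ be an elliptic curve, and take $U=X=Y\times E$. Then
$\kappa(X)=\dim X-1$, and $\alpha$ is a closed $1$-form on $Y$ with
values in $H_1(E,\R)$. The twist $X^\alpha$ is the flat principal
$E$-bundle whose monodromy is given by the periods of $\alpha$. It has
a multisection only if its class in the quotient of $H^1(Y,\shO_Y)$ by
the countable group $H^1(Y,H_1(E,\Z))$ is torsion. So a very general
twist is not algebraic, and no Hilbert scheme dominates $\Kur(X)$.
Nevertheless, Proposition~\ref{prop KS} shows that all the twists have
the same formal Kuranishi space.
\end{exe}

\section{Proof of the main Theorem}

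We start by comparing the Kodaira--Spencer algebras of $X$ and
$X^\alpha$. Let $f:U\to B^\circ$ be an elliptic open set.

\begin{lem}\label{lem average}
Let $\mathcal E$ be $\Theta_X$ or $\Omega^p_X$, with $p\geq0$, and let
$N\subset B^\circ$ be open. The Dolbeault complex of
$\mathcal E$-valued forms on $f^{-1}(N)$ with zero average is acyclic.
The same holds for the de Rham complex, and for forms with compact
support.
\end{lem}

\begin{proof}
These forms are the sections of bounded complexes of fine sheaves on
$B^\circ$, and the de Rham complex is filtered by the Dolbeault ones.
So it is enough to treat the Dolbeault complex when a single torus
$\R^2/\Z^2$ acts on $f^{-1}(N)$.

Let $v_1,v_2$ be the generators of the action, and write
$v_i=\xi_i+\bar\xi_i$ with $\xi_i$ holomorphic. Then
$\xi_2=\tau\xi_1$, where $\tau$ is an invariant holomorphic function
with no real values. The difference $\nu=L_{\xi_2}-\tau L_{\xi_1}$ of
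Lie derivatives is an invariant holomorphic endomorphism of
$\mathcal E$. It is $v\mapsto -v(\tau)\xi_1$ on $\Theta_X$, and
$d\tau\wedge\iota_{\xi_1}$ on $\Omega^p_X$. Since $\xi_1(\tau)=0$, we
have $\nu^2=0$.

On the Dolbeault complex,
$L_{\bar\xi_i}=[\debar,\iota_{\bar\xi_i}]$. Therefore
$$
\Pi:=L_{v_2}-\tau L_{v_1}-\nu
=[\debar,\ \iota_{\bar\xi_2}-\tau\iota_{\bar\xi_1}]
$$
is a null-homotopic chain map, and the homotopy commutes with $\av$.
On the Fourier component of weight $k\in\Z^2\setminus\{0\}$, the
operator $\Pi$ equals $c_k-\nu$, where $c_k=2\pi i(k_2-\tau k_1)$. Its
inverse there is $c_k^{-1}+c_k^{-2}\nu$, whose derivatives of each
order are locally bounded, uniformly in $k$. Thus $\Pi$ is bijective
on smooth forms with zero average, and this complex is acyclic.
\end{proof}

\begin{prop}\label{prop KS}
The DGLAs $\KS_X$ and $\KS_{X^\alpha}$ are quasi-isomorphic.
\end{prop}

\begin{proof}
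Let $L_K(X)\subset\KS_X$ be the sub-DGLA of the forms that are
invariant on some neighbourhood of $f^{-1}(K)$. The map
$t\mapsto t-\av t$ identifies $\KS_X/L_K(X)$ with the complex of germs
along $f^{-1}(K)$ of forms with zero average; it is onto because there
are invariant cut-off functions. This complex is acyclic by
Lemma~\ref{lem average}, so $L_K(X)\subset\KS_X$ is a
quasi-isomorphism. The same holds for $X^\alpha$.

The map $t\mapsto t^\alpha$ is locally a pull-back by a biholomorphism.
Hence it is an isomorphism of DGLAs from $L_K(X)$ to $L_K(X^\alpha)$,
with inverse given by $-\alpha$.
\end{proof}

Next, we look for a large elliptic open set. Let $X$ be a compact
K\"ahler manifold of dimension $n$ with $a(X)=n-1$. The general fibres
of its algebraic reduction give a family of curves in $X$. Let $B$ be
the normalization of the closure of this family in the cycle space of
$X$ \cite{Barlet}, and let $Z\subset B\times X$ be the reduced incidence
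variety, with projections
$$
f:Z\to B,\qquad p:Z\to X.
$$
Then $B$ is Moishezon and $p$ is bimeromorphic. Each reduced fibre
$Z_b$ is a connected curve, namely the support of the cycle
parametrized by $b$. All these cycles have the same volume, so a given
irreducible curve equals $Z_b$ for only finitely many $b$.

Let $\Ex\subset Z$ be the analytic set of the points that are not
isolated in their $p$-fibre. By Zariski's main theorem, $p$ maps
$Z\setminus\Ex$ isomorphically onto $X\setminus p(\Ex)$. We call
$b\in B$ \emph{good} if $Z_b$ is a smooth curve of genus one, disjoint
from $\Ex$.

\begin{lem}\label{lem good}
There is a proper analytic subset $\Sigma\subset B$ such that all the
points of $B\setminus\Sigma$ are good and all the irreducible
components of $f^{-1}(\Sigma)$ are Moishezon.
\end{lem}

\begin{proof}
Let $W\subset Z$ be a subvariety that is not Moishezon, and put
$\Delta=f(W)$. Then $\dim W=\dim\Delta+1$, so $W$ is a component of
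$f^{-1}(\Delta)$. By (M3), no proper analytic subset of $W$ dominates
$\Delta$. We apply this to the singular and critical loci of
$W\to\Delta$, and to the intersections of $W$ with the other components
of $f^{-1}(\Delta)$. For $b$ outside a proper analytic subset of
$\Delta$, we find that $W_b$ is smooth, and that it is open and closed
in $Z_b$. Thus $W_b=Z_b$. In particular $W\to\Delta$ is an algebraic
reduction, and $W_b$ has genus one by (M2).

We claim that $W\not\subset\Ex$. Otherwise we may replace $W$ by a
component of $\Ex$ containing it, and then $W'=p(W)$ has smaller
dimension than $W$. The variety $W'$ is not Moishezon, because
$W\subset B\times W'$. By (M1), $a(W')=\dim W'-1$. Meromorphic functions
on $W'$ pull back to $W$, so they are constant on the general curve
$W_b$. Hence the algebraic reduction of $W'$ induces a dominant
meromorphic map from $\Delta$ to a variety of dimension $\dim W'-1$,
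and $W_b$ is a component of the corresponding fibre in $W'$. Since a
curve comes from only finitely many $b$, this map is generically
finite. We get $\dim W=\dim W'$, a contradiction. It follows that
$W\cap\Ex$ does not dominate $\Delta$. So all the points of $\Delta$
outside a proper analytic subset are good.

We now prove, by induction on the dimension, that each subvariety
$\Delta\subset B$ has an analytic subset that contains all its points
that are not good, and whose preimage has Moishezon components. If all
the components of $f^{-1}(\Delta)$ are Moishezon, we take $\Delta$
itself. Otherwise, let $W$ be a component that is not Moishezon, and let
$W_1$ be a component of dimension $\dim\Delta+1$. The fibres of $W_1$
over all the points of $\Delta$ have positive dimension, so they
contain the irreducible curve $Z_b=W_b$ for general $b\in f(W)$.
Therefore $W=W_1$ and $f(W)=\Delta$. The points of $\Delta$ that are not
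good then lie in a proper analytic subset, to whose components we apply
the induction hypothesis.

For $\Delta=B$ this gives $\Sigma$, and $\Sigma\neq B$ because $Z$ is
not Moishezon.
\end{proof}

We add to $\Sigma$ one general point $b_0$, and we put
$$
F=Z_{b_0},\qquad B^\circ=B\setminus\Sigma,\qquad
U=f^{-1}(B^\circ)\subset X,\qquad D=X\setminus U.
$$
Then $B^\circ$ is connected and not compact. The set
$D=p(f^{-1}(\Sigma))$ is analytic, it contains $F$, and its components
are Moishezon.

\begin{lem}\label{lem elliptic}
The map $f:U\to B^\circ$ is an elliptic open set of $X$.
\end{lem}

\begin{proof}
Let $b\in B^\circ$, and let $\mu E$ be the corresponding cycle, with
$E=Z_b$. Choose a tubular neighbourhood $\mathcal T$ of $E$ and a
connected neighbourhood $N$ of $b$ with $f^{-1}(N)\subset\mathcal T$.
For general $t\in N$, the retraction onto $E$ has degree $\mu$ on the
torus $Z_t$. So the image of $\pi_1(Z_t)$ has index $\mu$ in
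$\pi_1(\mathcal T)=\Z^2$. This subgroup does not depend on the general
point $t$, since $N$ is normal and connected.

In the associated Galois covering $\mathcal T'$, the preimage $E'$ of
$E$ is connected, and the deck group acts on it by translations. The
preimage of a general $Z_t$ consists of $\mu$ curves, each homologous to
$E'$. Let $N'\subset\mathcal T'$ be the preimage of $f^{-1}(N)$, and let
$f':N'\to B'$ be the first map in the Stein factorization of $N'\to N$.
It is equidimensional and $B'$ is normal, so its fibres form an
analytic family of cycles \cite{Barlet}. Comparing homology classes, we
see that $E'$ has multiplicity one in this family.

Consequently, if a local function $u$ on $N'$ restricts to a
coordinate on $E'$, the finite map germ $(f',u)$ to $B'\times\C$ has
degree one. Its target is normal, so it is an isomorphism. Thus $B'$ is
smooth at $f'(E')$ and $f'$ is a submersion along $E'$. After shrinking
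$N$, this is the required local form.
\end{proof}

\begin{teo}\label{teo twist}
Let $X$ be a compact K\"ahler manifold with $a(X)=\dim X-1$. Then there
is a sequence of projective complex structures on $X$, converging
smoothly to the given one, whose Kodaira--Spencer algebras are all
quasi-isomorphic to $\KS_X$.
\end{teo}

\begin{proof}
By Proposition~\ref{prop KS}, it suffices to find projective twists
$X^\alpha$ with $\alpha$ arbitrarily small.

Let $\mathcal N$ be the kernel of $H^2(X,\Q)\to H^2(D,\Q)$, and let
$\widetilde D$ be the disjoint union of projective resolutions of the
components of $D$. Then $\mathcal N$ is also the kernel of
$H^2(X,\Q)\to H^2(\widetilde D,\Q)$. This is Deligne's weight argument
\cite[8.2]{Deligne}, which applies in class $\mathcal C$ by
\cite{Fujiki}. Hence $H^2(X,\Q)/\mathcal N$ is a polarizable Hodge
structure. The degree on $F$ is a non-zero morphism from it to
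$\Q(-1)$, and this morphism splits by semisimplicity. So there is a
closed real $(1,1)$-form $\eta$ on $X$, with $\int_F\eta=1$, whose class
is rational modulo $\mathcal N_\R$. The rational classes are therefore
dense in $[\eta]+\mathcal N_\R$.

The space $\mathcal N_\R$ is the image of $H^2_c(U,\R)$. By
Lemma~\ref{lem average}, we can choose a space $\mathcal U$ of closed
invariant real $2$-forms with compact support in $U$, mapping
isomorphically onto $\mathcal N_\R$. All their supports lie over one
compact set $K\subset B^\circ$.

We may assume that $\eta$ is invariant near $f^{-1}(K)$. Indeed, by
Lemma~\ref{lem average} we have $\eta-\av\eta=\debar\zeta$ on $U$, for a
$(1,0)$-form $\zeta$ with zero average. The form $\de\zeta$ is
holomorphic with zero average, so it vanishes. By the same lemma,
$\bar\zeta$ is $\debar$-exact. Thus $\eta-\av\eta=i\de\debar\varphi$ for
a real function $\varphi$ on $U$. We replace $\eta$ by
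$\eta-i\de\debar(\chi\varphi)$, where $\chi$ has compact support in $U$
and equals $1$ near $f^{-1}(K)$.

Let $v,v'$ be local sections of $\V$. For a closed invariant $2$-form
$u$, Cartan's formula shows that $\iota_vu$ is closed and that
$u(v,v')$ is locally constant. In particular, near $K$, the form $\eta$
defines a flat pairing on $\V$. It is non-degenerate, since $\eta$ has
positive degree on the fibres. If $u\in\mathcal U$, then $u(v,v')=0$,
because $u$ has compact support and $B^\circ$ is connected and not
compact. So $\iota_vu$ is basic, and the equation
$$
\eta\bigl(v,\alpha(\,\cdot\,)\bigr)=\iota_vu\qquad\text{for all }v
$$
defines a closed basic $\V$-valued $1$-form $\alpha$. It is supported
over $K$ and depends linearly on $u$. By (\ref{eq twisted form}),
$\iota_v(\eta^\alpha-\eta)=\iota_vu$. Therefore
$$
\eta+u=\eta^\alpha+\beta,
$$
where $\beta$ is closed, basic and supported over $K$.

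Now take $u$ arbitrarily small, and such that $\lambda=[\eta+u]$ is
rational. Then $X^\alpha$ is K\"ahler, by the stability theorem of
Kodaira and Spencer, and $\eta^\alpha$ has type $(1,1)$ on $X^\alpha$.
The set $Z$ is still analytic in $B\times X^\alpha$. Choose a projective
resolution $\widetilde B\to B$, and a composition of smooth blow-ups
$\widetilde X\to X^\alpha$ on which the meromorphic map to
$\widetilde B$ becomes a morphism $q:\widetilde X\to\widetilde B$. The
form $\beta$ defines a class in $H^2_c(B^\circ,\R)$, and hence one in
$H^2(B,\R)$. So on $\widetilde X$ we have
$$
\lambda=e+q^*\gamma,\qquad \gamma\in H^2(\widetilde B,\R),
$$
where $e$ has type $(1,1)$ and degree one on the general fibre. The
projection formula gives $q_*(\lambda^2)=q_*(e^2)+2\gamma$, so that
$$
\lambda-\tfrac12\,q^*q_*(\lambda^2)=e-\tfrac12\,q^*q_*(e^2).
$$
The left side is rational and the right side has type $(1,1)$. Thus
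$\widetilde X$ carries a line bundle of positive degree on the general
fibre of $q$. Since $\widetilde B$ is projective, $\widetilde X$ is
Moishezon. Hence $X^\alpha$ is projective.
\end{proof}

We turn to the algebraicity of germs. Let $S$ be defined near
$0\in\C^N$ by holomorphic functions $g=(g_1,\dots,g_r)$, and put
$P=\C\{x_1,\dots,x_N\}$. Let $\shM$ be the quotient of $\shO_S^r$ by the
submodule generated by $\de_1g,\dots,\de_Ng$, and let $M=\shM_0$.

We write $\Omega=\Omega_{P/\Q}$ for the module of K\"ahler differentials
of $P$ as an abstract ring. By Popescu's theorem \cite{Popescu}, a
regular ring containing $\Q$ is a filtered colimit of smooth
$\Q$-algebras. In particular, $\Omega$ is a flat $P$-module. Our
obstruction is the class
$$
\varepsilon=\sum_a e_a\otimes dg_a\ \in\ M\otimes_P\Omega,
$$
where $e_1,\dots,e_r$ are the standard generators of $M$.

\begin{lem}\label{lem epsilon}
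If $\varepsilon=0$, then $(S,0)$ is a germ of a scheme of finite type
over $\C$, and $(S,0)\times(\C^m,0)\cong(T_\C^{an},w)$ for some $m$, some
scheme $T$ of finite type over $\Q$ and some $w\in T(\C)$.
\end{lem}

\begin{proof}
By hypothesis, there are $\theta_1,\dots,\theta_N\in\Omega$ such that
\begin{equation}\label{eq theta}
dg_a\equiv\sum_i(\de_ig_a)\,\theta_i\pmod{(g)\Omega}
\qquad\text{for all }a.
\end{equation}
Let $\pi:\Omega\to\bigoplus_iP\,dx_i\subset\Omega$ be the projector given
by $\pi(du)=\sum_i(\de_iu)\,dx_i$. Applying $\pi$ to (\ref{eq theta}), we
see that $\theta_i$ can be replaced by $\theta_i-\pi\theta_i+dx_i$. So
we may assume that $\pi\theta_i=dx_i$.

The relations (\ref{eq theta}) already hold in a smooth $\Q$-algebra
$\Lambda$ mapping to $P$. That is, there are lifts $G_a\in\Lambda$ of
$g_a$ and $\vartheta_i\in\Omega_{\Lambda/\Q}$ of $\theta_i$ such that
\begin{equation}\label{eq descended}
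dG_a\in\sum_i\Lambda\,\vartheta_i+(G)\,\Omega_{\Lambda/\Q}.
\end{equation}
Let $T=\operatorname{Spec}\Lambda/(G)$, and let $W$ be the manifold of
complex points of $\operatorname{Spec}\Lambda$. The map $\Lambda\to P$
gives a holomorphic germ $\phi:(\C^N,0)\to(W,w)$, with $\phi^*G=g$ and
$\phi^*\vartheta_i=dx_i$. So $\phi$ is an immersion, and the common
kernel of the $\vartheta_i$ is, near $w$, a subbundle of $\Theta_W$
complementary to its image.

Choose a holomorphic frame $v_1,\dots,v_m$ of this subbundle. By
(\ref{eq descended}), each $v_l$ preserves the ideal $(G)$, and hence so
does its flow. Therefore
$$
(x,t)\longmapsto\exp(t_1v_1)\circ\dots\circ\exp(t_mv_m)\bigl(\phi(x)\bigr)
$$
is an isomorphism of germs $\C^N\times\C^m\to W$ that carries
$S\times\C^m$ onto $T_\C^{an}$.

Finally, let $W'$ be an algebraic subvariety of $W$ that is smooth at
$w$ and has the same tangent space there as the image of $\phi$. In the
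coordinates $(x,t)$ it is a graph over $\C^N$. Thus the germ of the
scheme $T_\C\cap W'$ at $w$ is isomorphic to $(S,0)$.
\end{proof}

The class $\varepsilon$ is detected by finite jets along the associated
primes of $M$. For such a prime $\p$, let $L$ be the fraction field of
$P/\p$, and put $L_k=L[h]/(h)^k$, where $h=(h_1,\dots,h_N)$. Taylor
expansion gives a homomorphism
$$
\iota:P\to L_k,\qquad
\iota(u)=\sum_{|I|<k}(\de^Iu\bmod\p)\,\frac{h^I}{I!}.
$$
Derivations of $L$ act on $L_k$ through the coefficients.

\begin{lem}\label{lem jets}
Suppose that, for every associated prime $\p$ of $M$, every $k$ and
every derivation $\delta:L\to L$, the element $\delta\iota(g)\in L_k^r$
has zero image in $M\otimes_PL_k$. Then $\varepsilon=0$.
\end{lem}

\begin{proof}
Let $u_1,\dots,u_c\in P$ be regular parameters of $P_\p$. Their gradients
are linearly independent over $L$, because the germ defined by $\p$ is
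generically smooth. So their Taylor expansions form a regular sequence
in $L[[h]]$, and $P_\p\to L[[h]]$ is faithfully flat. By Krull's
intersection theorem, a $P_\p$-module of finite length therefore embeds
in its tensor product with $L_k$, for large $k$. By primary
decomposition, $M$ embeds in $\bigoplus_\p M_\p/\p^lM_\p$ for large $l$.
Hence
$$
M\longrightarrow\bigoplus_\p M\otimes_PL_k
$$
is injective for large $k$. Since $\Omega$ is flat, it is enough to show
that $\varepsilon$ vanishes in each $M\otimes_PL_k\otimes_P\Omega$.

Consider the $L_k$-linear map
$$
L_k\otimes_P\Omega\longrightarrow
(L_k\otimes_L\Omega_{L/\Q})\oplus L_k^N,\qquad
du\longmapsto\bigl(d_L\iota(u),\ \iota(\de_1u),\dots,\iota(\de_Nu)\bigr),
$$
where $d_L$ differentiates the coefficients. Modulo $(h)$, the kernel of
its first component is spanned by $du_1,\dots,du_c$, by the conormal
sequence. The second component is injective on this span. So the map is
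injective modulo $(h)$. Both modules are flat, hence free, over the
local Artinian ring $L_k$. It follows that the map is split injective,
and it stays injective after tensoring with $M\otimes_PL_k$.

The first component of the image of $\varepsilon$ vanishes by
hypothesis. The others are the classes of the $\iota(\de_ig)$, which
vanish by the definition of $M$.
\end{proof}

From now on, $S$ is the base of the Kuranishi family of $X$.

\begin{lem}\label{lem factor}
Let $s_i\to s$ in $S$, and suppose that $R(X_{s_i})\cong R(X_s)^{\sigma_i}$
with $\sigma_i\in\Aut(\C)$. Then
$\widehat\shO_{S,s_i}\cong\widehat\shO_{S,s}^{\,\sigma_i}$ for large $i$.
\end{lem}

\begin{proof}
By (K1), the two rings are power series rings over $R(X_s)^{\sigma_i}$,
in $k_i$ and $k$ variables respectively. To a complete local
$\C$-algebra we attach two numbers: its embedding dimension, and the
dimension of the space of tangent vectors that extend to derivations.
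Both are invariant under conjugation, and both increase by one when a
variable is adjoined.

The first number is upper semicontinuous on $S$, so $k_i\leq k$ for large
$i$. The second is the dimension of the space of values of the local
holomorphic vector fields on $S$, because derivations commute with
completion. It is lower semicontinuous, so $k_i\geq k$ for large $i$.
\end{proof}

\begin{teo}\label{teo criterion}
Let $X$ be a compact complex manifold. Suppose that every $s\in S$ near
$0$ is the limit of a sequence $s_i$, possibly constant, such that
$X_{s_i}$ is projective and $R(X_{s_i})\cong R(X_s)$. Then
$\varepsilon=0$.
\end{teo}

\begin{proof}
We check the hypothesis of Lemma~\ref{lem jets}. Fix $k$ and an
associated prime $\p$ of $M$, of dimension $d$.

Let $Y_d$ be the union of the $d$-dimensional components of the support
of $\mathcal Ext^{N-d}_{\shO_{\C^N}}(\shM\oplus\shO_S,\shO_{\C^N})$. By the
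Auslander--Buchsbaum formula, $s\in Y_d$ if and only if
$\widehat\shM_s\oplus\widehat\shO_{S,s}$ has an associated prime of
dimension $d$. Now $\shM$ is the cokernel of the transpose of a
presentation of $\Omega^1_S$. So $\widehat\shM_s$ is determined, up to
free summands, by the algebra $\widehat\shO_{S,s}$. Thus the condition
$s\in Y_d$ depends only on this algebra, and it is invariant under
conjugation.

The prime $\p$ defines a component $Y$ of $Y_d$ at $0$, of which we take
a small irreducible representative. Let $Y^\circ\subset Y$ be the dense
connected set of its points at which $Y_d$ is smooth.

Put $\Jet=(\C[h]/(h)^k)^r$, and let $j(z)\in\Jet$ be the jet of $g(z+h)$.
Let $\mathcal G$ be the group generated by the automorphisms of
$\C[h]/(h)^k$ and the invertible $r\times r$ matrices over it. This is a
connected algebraic group, and its action on $\Jet$ is defined over $\Q$.
An isomorphism between two quotients of $\C[[h]]$ lifts to an
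automorphism of $\C[[h]]$, and two $r$-tuples generating the same ideal
differ by an invertible matrix. Hence, if $z\in Y^\circ$ and $z'\in S$ is
close to $z$,
\begin{equation}\label{eq conjugate}
\widehat\shO_{S,z'}\cong\widehat\shO_{S,z}^{\,\sigma}
\quad\Longrightarrow\quad
z'\in Y^\circ\ \text{ and }\
\mathcal G\,j(z')=\mathcal G\,\sigma(j(z)).
\end{equation}
Let $\rho$ be the maximal rank of the holomorphic map
$$
\Phi:\mathcal G\times Y^\circ\to\Jet,\qquad \Phi(\gamma,z)=\gamma\,j(z).
$$

We claim that the coordinates of every point $y$ in the image of $\Phi$
generate a field of transcendence degree at most $\rho$ over $\Q$. Let
$y\in\mathcal G\,j(z)$. By the hypothesis, Lemma~\ref{lem factor} and
(\ref{eq conjugate}), we may assume that $X_z$ is projective. Embed it in
a projective space, and let $t$ be its Hilbert point. Let $W$ and $V$ be
the Zariski closures over $\overline\Q$ of $(t,y)$ and of $y$. Since
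$(t,y)$ is a generic point, the projection $W(\C)\to V(\C)$ is a
submersion of manifolds near it.

Almost every point $(t',y')$ of $W(\C)$ is generic over $\overline\Q$,
and so it equals $\sigma(t,y)$ for some $\sigma\in\Aut(\C/\overline\Q)$.
If it is close to $(t,y)$, then, by (K2), the manifold $X_z^\sigma$
parametrized by $t'$ is isomorphic to a fibre $X_{z'}$ with $z'$ close to
$z$. By (K3), Lemma~\ref{lem factor} and (\ref{eq conjugate}), we get
$z'\in Y^\circ$ and $y'\in\mathcal G\,j(z')$. So the image of $\Phi$
contains a subset of positive measure of $V(\C)$. On the other hand, this
image is a countable union of manifolds of dimension at most $\rho$.
Therefore $\dim V\leq\rho$, which proves the claim.

There are only countably many subvarieties of $\Jet$ defined over $\Q$.
By the claim and Baire's theorem, the Zariski closure $H$ over $\Q$ of
the image of $\Phi$ has dimension at most $\rho$. It is stable under
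$\mathcal G$. So, for $z$ in a dense open subset of $Y^\circ$, the point
$j(z)$ is smooth on $H$, and the tangent space of $H$ there is the image
of $d\Phi_{(1,z)}$. This image lies in the submodule of $\Jet$ generated
by the jets of the $\de_ig(z+h)$ and of the $g_a(z+h)e_b$.

Let $p_1,\dots,p_l$ be polynomials with rational coefficients that
generate the ideal of $H$. We have shown that, for general $z\in Y$, the
common kernel of the $dp_\nu$ at $j(z)$ lies in the submodule just
described. This is an inclusion between the kernel and the image of two
matrices of holomorphic functions on $Y$, so it also holds over the
field $L$. In other words, a vector of $L_k^r$ that is annihilated by all
the $dp_\nu$ at $\iota(g)$ has zero image in $M\otimes_PL_k$.

Let $\delta$ be a derivation of $L$. Applying it to the equations
$p_\nu(\iota(g))=0$, we see that $\delta\iota(g)$ is such a vector.
\end{proof}

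\begin{cor}\label{cor main}
Let $X$ be a compact K\"ahler manifold of dimension $n$. Assume that
$\kappa(X)\geq n-1$, or that every sufficiently small deformation of $X$
has algebraic dimension at least $n-1$. Then $\Kur(X)$ is a germ of a
scheme of finite type over $\C$. Its product with a suitable smooth germ
is the germ, at a complex point, of a scheme of finite type over $\Q$.
\end{cor}

\begin{proof}
After shrinking $S$, all the fibres $X_s$ are K\"ahler. By a theorem of
Z.~Hu and K.~Liu \cite[Corollary~1.2]{HuLiu}, the plurigenera are
constant in a smooth proper family of compact K\"ahler manifolds over a
connected manifold. We apply it over resolutions of the components of
$S$ through $0$. If $\kappa(X)\geq n-1$, we get
$a(X_s)\geq\kappa(X_s)\geq n-1$. So the first assumption implies the
second.

If $a(X_s)=n$, then $X_s$ is projective. If $a(X_s)=n-1$, then
Theorem~\ref{teo twist}, (K2) and (K3) give a sequence $s_i\to s$ with
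$X_{s_i}$ projective and $R(X_{s_i})\cong R(X_s)$. Thus $\varepsilon=0$ by
Theorem~\ref{teo criterion}, and Lemma~\ref{lem epsilon} applies.
\end{proof}

\begin{oss}
The preprint \cite{HuLiu} is used only to pass from the Kodaira
dimension of $X$ to the algebraic dimension of the nearby fibres. Under
the second assumption of Corollary~\ref{cor main}, the proof does not
depend on it. Theorem~\ref{teo criterion} holds without any assumption
on the Kodaira dimension. However, its hypothesis fails for the K\"ahler
manifolds of C.~Voisin \cite{Voisin}, which have no projective
deformations, so it cannot settle the general K\"ahler case.
\end{oss}

\end{document}
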